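\documentclass[12pt, oneside]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\usepackage[a4paper,left=2cm,top=3cm,right=2cm,bottom=2cm]{geometry}
\usepackage{indentfirst}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=black}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dv}{div}

\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{definition}[example]{Definition}
\newtheorem{remark}[example]{Remark}
\theoremstyle{plain}
\newtheorem{proposition}[example]{Proposition}
\newtheorem{theorem}[example]{Theorem}
\newtheorem{lemma}[example]{Lemma}
\newtheorem{corollary}[example]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\f}{\mathcal{F}}
\newcommand{\g}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
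\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}

\begin{document}

\title[Algebraic models for singular Riemannian foliations]{Algebraic models for singular Riemannian foliations with non-closed leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the hypothesis of closed leaves from the algebraicity theorem of Lytchak and Radeschi. Every singular Riemannian foliation of a round sphere is the pullback, by a polynomial map, of the orbit foliation of a connected subgroup of a torus acting linearly. The proof uses the homothetic invariance of the Molino sheaf to show that the form which defines the leaves inside their closures is rational, and then logarithmic. As an application, we obtain that the module of vector fields tangent to an arbitrary singular Riemannian foliation is locally generated by finitely many fields, which are polynomial in suitable coordinates. In particular, this module is always a singular foliation in the sense of Androulidakis and Skandalis.
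\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Near any point, a singular Riemannian foliation is the product of a plaque with the cone over a singular Riemannian foliation of a round sphere \cite{molino}. Foliations of spheres are therefore the local models of the whole theory. They are far from being classified, but when their leaves are \emph{closed} they are known to be algebraic. This was shown by M\"unzner for isoparametric hypersurfaces \cite{munzner}, and in general by Lytchak and Radeschi \cite{lytchak}, who proved that the leaves are the fibers of a polynomial map. Their theorem led to the description of smooth basic functions in \cite{mendes}, and to the correspondence between manifold submetries and Laplacian algebras in \cite{mendes2,mendes3}. It was recently extended to compact normal homogeneous spaces in \cite{lin}.

All these algebraicity results need closed leaves, because they rest on averaging over the leaves. For a non-closed foliation $\f$, averaging only detects the foliation $\overline{\f}$ by leaf closures \cite{alex4}, and gives no information on how the leaves wind inside their closures. The problem we address is whether $\f$ itself has an algebraic description. For regular foliations of spheres this follows from their classification \cite{gromoll,wilking}, but to our knowledge it was open in the singular case. Non-closed leaves cannot be fibers of a polynomial map, as the irrational linear flows on $\mathbb{S}^3\subset\C^2$ show. We prove that linear examples of this kind account for all the failure.

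\begin{thmx}\label{theoremA}
Let $\f$ be any singular Riemannian foliation of the round sphere $\mathbb{S}^{n-1}$. There exist a map $\pi=(f_1,\dots,f_s)\colon\R^n\to\C^s$, with homogeneous polynomial components, and a connected Lie subgroup $H$ of the diagonal torus $\mathbb{T}^s<\mathrm{U}(s)$, such that the leaves of $\f$ are the path components of the preimages of the $H$-orbits in $\mathbb{S}^{n-1}$. The map $\pi$ and the torus $T=\overline{H}$ can be chosen to depend only on $\overline{\f}$, whose leaves are the preimages of the $T$-orbits.
\end{thmx}

This is Theorem \ref{theorem: structure} in the text. It says that $\f$ is determined by its closure together with one subspace of the Lie algebra of $T$, and the case $H=\{1\}$ is the theorem of \cite{lytchak}. It can be seen as a singular counterpart, for spheres, of the torus model of Haefliger and Salem for regular Riemannian foliations of simply connected manifolds \cite{haefliger} (see also \cite{ghys}). The components of $\pi$ come from the following fact about closed foliations, which appears below as Theorem \ref{theorem: semi-invariants}.

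\begin{thmx}\label{theoremB}
Let $\g$ be a closed singular Riemannian foliation of a round sphere. Every complex factor of a non-zero homogeneous basic polynomial has constant modulus along the leaves. These factors span a finitely generated algebra which is preserved by the Laplacian.
\end{thmx}

Our main application concerns arbitrary manifolds. Two notions of singular foliation are in use, which are compared in \cite{invitation}. In Molino's theory a singular foliation is a partition into leaves, and nothing is assumed about the size of the module $\mathfrak{X}(\f)$ of vector fields tangent to them. In the work of Androulidakis and Skandalis \cite{androulidakis} it is a locally finitely generated involutive module of vector fields. If the infinitesimal foliations of $\f$ are closed, then $\mathfrak{X}(\f)$ is locally finitely generated, by \cite{lytchak} and a flatness theorem of Malgrange. The module of the octonionic Hopf foliation is computed explicitly in \cite{nahari}. We show that no hypothesis is needed.

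\begin{thmx}\label{theoremC}
Let $\f$ be any singular Riemannian foliation of a Riemannian manifold $M$. Each point of $M$ lies in a chart on which $\mathfrak{X}(\f)$ is generated by finitely many polynomial vector fields. If $M$ is a round sphere, then $\mathfrak{X}(\f)$ is globally generated by finitely many polynomial vector fields.
\end{thmx}

This is Theorem \ref{theorem: finite generation}. It follows that $\mathfrak{X}(\f)$ has a holonomy groupoid and, over relatively compact open sets, a universal Lie $\infty$-algebroid (see Corollary \ref{corollary: groupoid}).

The starting point of the proof is an idea of Caramello \cite[Section 5.1]{caramello}: the Molino sheaf commutes with radial vector fields, and is therefore invariant under homothetic transformations. In that paper this gives equivariant retractions for a localization theorem. Here we apply it to the $1$-form $\theta$ dual to the Molino sheaf. Invariance under the homotheties centered at the origin makes $\theta$ homogeneous, and invariance under those centered at the largest singular strata controls its singularities. We do not assume that the Molino sheaf is smooth. We then restrict $\theta$ to horizontal lines and use that the focal points on such a line are real, which forces $\theta$ to be rational. This step is an elementary relative of the theorem that formal meromorphic functions along a line in projective space are rational \cite{hironaka}. Reading off constancy along leaves from the position of focal points is a classical device (see \cite{munzner,alex5}). Finally we put $\theta$ in logarithmic form, in the manner of Darboux, and its poles yield the polynomials of Theorem \ref{theoremB}.

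\section{Infinitesimal foliations}

\subsection{Preliminaries}

A \textit{singular Riemannian foliation} $\f$ of a Riemannian manifold $M$ is a partition into connected immersed submanifolds such that $\mathfrak{X}(\f)$ spans all their tangent spaces, and such that a geodesic normal to one leaf is normal to every leaf it meets. Such geodesics are called \textit{horizontal}. We write $\f(x)$ for the leaf through $x$ and $T_x\f$ for its tangent space. The \textit{strata} are the connected components of the unions of leaves of a given dimension. They are embedded submanifolds, and the singular ones have codimension at least $2$.

Suppose $M$ is complete, and let $P$ be a relatively compact, saturated open subset of a saturated submanifold which lies in a stratum. On a thin tube around $P$ consider the closest point projection $\rho$ and the homothetic transformations $h_\lambda(\exp v)=\exp(\lambda v)$, for $0\leq\lambda\leq1$. By the homothetic lemma (see \cite[Lemma 6.2]{molino} and \cite[Section 3.2]{caramello}), each $h_\lambda$ maps leaves into leaves, and $\rho=h_0$ restricts to a submersion from each leaf to a leaf. In particular
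\begin{equation}\label{eq: dimension}
\dim\f(y)=\dim\f(\rho(y))+\dim(T_y\f\cap\ker d\rho).
\end{equation}

We use Molino's structural theory in the following form (see \cite[Chapter 6]{molino}, \cite{alex4}, and the account in \cite[Section 3.1]{caramello}).

\begin{theorem}\label{theorem: molino}
Let $\f$ be a singular Riemannian foliation of a complete manifold.
\begin{enumerate}
\item The leaf closures form a singular Riemannian foliation $\overline{\f}$, and each of them lies in a stratum of $\f$.
\item There is a locally constant sheaf of Lie algebras $\mathscr{C}_\f$, the Molino sheaf, whose sections $X$ are represented by continuous vector fields and restrict to smooth transverse Killing fields on each stratum. Their values $X_x$ span $T_x\overline{\f}/T_x\f$.
\item A section of $\mathscr{C}_\f$ is determined by its restriction to the regular locus, where it commutes with every globally defined transverse vector field.
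\end{enumerate}
\end{theorem}

An \textit{infinitesimal foliation} is a singular Riemannian foliation of a Euclidean space $V=\R^n$ having $\{0\}$ as a leaf. Equivalently, it is the cone over a singular Riemannian foliation of the unit sphere. From now on $\f$ is an infinitesimal foliation and $\g=\overline{\f}$. We put $m=\codim\g$, and denote by $V^\circ$ the regular locus of $\g$, which is connected and dense. The terms \textit{basic} and \textit{horizontal} refer to $\g$ unless we say otherwise. Since $V$ is simply connected, $\mathscr{C}_\f$ is constant, and its algebra $\fa$ of global sections is Abelian by item (3).

\begin{lemma}\label{lemma: strata}
Each stratum of $\g$ is contained in a stratum of $\f$. In particular, $\f$ is regular on $V^\circ$.
\end{lemma}

\begin{proof}
Apply \eqref{eq: dimension} to both foliations, with $P=\g(p)$. If $y$ is close to $p$ and lies in the same stratum of $\g$, then $T_y\g\cap\ker d\rho=0$. Hence $T_y\f\cap\ker d\rho=0$ and $\dim\f(y)=\dim\f(p)$.
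\end{proof}

\subsection{Basic polynomials}

Polynomials on $V$ have complex coefficients, and $\ip{\cdot}{\cdot}$ is extended bilinearly to $V_\C=\C^n$. Let $A$ be the graded algebra of basic polynomials, and let $[p]$ denote the average of a function $p$ over the leaves of $\g$.

\begin{theorem}[{\cite{lytchak}}]\label{theorem: LR}
The algebra $A$ is finitely generated and separates the leaves of $\g$. If $p$ is a homogeneous polynomial, then $[p]$ is a homogeneous polynomial of the same degree, and $[\Delta p]=\Delta[p]$.
\end{theorem}

Since $2\ip{\nabla a}{\nabla p}=\Delta(ap)-a\Delta p-p\Delta a$, we have
\begin{equation}\label{eq: average}
[\ip{\nabla a}{\nabla p}]=\ip{\nabla a}{\nabla[p]}\qquad\text{for } a\in A.
\end{equation}
Let $K$ be the field of basic rational functions. It is the fraction field of $A$, because $b=p/p'\in K$ satisfies $b\,[p'\bar p']=[p\bar p']$. Hence $K$ is closed under $\Delta$ and under $\ip{\nabla\cdot}{\nabla\cdot}$.

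Fix real homogeneous $a_1,\dots,a_m\in A$ with generically independent gradients, and put
$$\delta=\det\big(\ip{\nabla a_i}{\nabla a_j}\big)\in A,\qquad \Omega=\{x\in V\ |\ \delta(x)\neq0\}\subset V^\circ.$$
On the saturated, dense, open cone $\Omega$, the fields $\nabla a_i$ frame the horizontal bundle and the leaves are the components of the fibers of $(a_1,\dots,a_m)$. For $b\in K$, the form $db$ is a $K$-linear combination of the $da_i$, so $K$ is algebraic over $\C(a_1,\dots,a_m)$.

\subsection{Walls}\label{section: walls}

Let $\Sigma$ be a singular stratum of $\g$ with leaves of dimension $e$. Then $m-(\dim\Sigma-e)\geq1$ is the codimension of the foliation that $\g$ induces on a normal space $\nu_p\Sigma$. We call $\Sigma$ a \textit{wall} when $\dim\Sigma-e=m-1$, so that this foliation is by concentric spheres. The union $V^\flat$ of $V^\circ$ with all the walls is an open cone.

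By Theorem \ref{theorem: LR} a wall $\Sigma$ is semialgebraic, and being smooth it is real analytic \cite[Proposition 8.1.8]{bochnak}. Near $p\in\Sigma$, an analytic orthonormal frame of $\nu\Sigma$ gives analytic coordinates $(\rho,z)\in\Sigma\times\R^k$, with $k\geq2$. Put $r=|z|$. The plaques of $\g$ are obtained by intersecting the preimages under $\rho$ of the plaques of $\Sigma$ with the level sets of $r$. We refer to the common level sets of $\rho$ and $r>0$ as \textit{normal spheres}. If $k=2$ we write $z_1+\mathrm{i}z_2=re^{\mathrm{i}\varphi}$. By convention, \emph{terms containing $\varphi$ are omitted when $k\geq3$}.

A linear function which is constant on a sphere vanishes. Letting $r\to0$, we obtain for any smooth function $w$ near $p$ that
\begin{equation}\label{eq: flat}
\text{if $\partial_rw$ is constant on the normal spheres, then $\partial w/\partial z_i=O(r)$ for all $i$.}
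\end{equation}

\begin{lemma}\label{lemma: angle}
The function $\Delta r$ is constant on plaques. If $k=2$, then $\nabla\varphi=r^{-2}\partial_\varphi+Z$, where $Z$ is a smooth field orthogonal to the fibers of $\rho$, and $\Delta\varphi$ is bounded near $p$.
\end{lemma}

\begin{proof}
On $\Omega$ the function $r$ is locally a function of the $a_i$, which gives the first claim. If $(e_1,e_2)$ is the normal frame, then $r^{-2}\ip{\partial_\varphi}{\cdot}=d\varphi+\rho^*\ip{de_1}{e_2}$, which gives the second. Let $J$ be the density of the Euclidean volume with respect to $d\mathrm{vol}_\Sigma\,dz$. Since $\Delta r=1/r+\partial_r\log J$, we can apply \eqref{eq: flat} to $\log J$. Therefore $\Delta\varphi=r^{-2}\partial_\varphi\log J+\dv Z$ is bounded.
\end{proof}

Let $0\neq q\in A$. Near a point of $\Sigma$ we can write $q=r^{2l}w$, with $w$ analytic and not identically zero on $\Sigma$. We say that $p\in\Sigma$ is \textit{$q$-generic} if $w(p)\neq0$. This property is constant along leaves, and it fails only on a proper analytic subset of $\Sigma$. In the factorial ring of complex valued analytic germs at $p$, the element $r^2$ is irreducible if $k\geq3$, and equals $(z_1+\mathrm{i}z_2)(z_1-\mathrm{i}z_2)$ if $k=2$. So near a $q$-generic point every polynomial factor $f$ of $q$ has the form
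\begin{equation}\label{eq: factor}
f=r^{\alpha}e^{\mathrm{i}\beta\varphi}w_f,\qquad \alpha,\beta\in\Z,\quad w_f\text{ analytic},\quad w_f(p)\neq0.
\end{equation}

\section{Horizontal lines}

\subsection{Generic lines}

For $x\in V$ and $c\in\R^m$ we write
$$v=v(x,c)=\sum_i c_i\nabla a_i(x),\qquad \Phi_t(x,c)=x+tv(x,c).$$
This is a polynomial map in $(x,c,t)$, and we also let $t$ be complex. As $(x,c)$ ranges over $\Omega\times\R^m$, we obtain all horizontal lines through points of $\Omega$.

\begin{lemma}\label{lemma: equifocal}
Let $L\subset\Omega$ be a leaf of $\g$.
\begin{enumerate}
\item For $a\in A$ and $c\in\R^m$, the polynomial $t\mapsto a(\Phi_t(x,c))$ does not depend on $x\in L$. In particular, for real $t$ the map $\Phi_t(\cdot,c)$ sends $L$ into a leaf.
\item The Jacobian of $\Phi_t\colon L\times\R^m\to V$ at $(x,c)$ is a polynomial in $t$ whose roots are all real.
\end{enumerate}
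\end{lemma}

\begin{proof}
Near $L$ the foliation is given by a Riemannian submersion, and $v(\cdot,c)$ is the horizontal lift of a single vector. This proves (1) for small $t$, hence for all $t$. The Jacobian in (2) is $\pm\sqrt{\delta(x)}\,t^m\det(1-tS_v)$, where $S_v$ is the shape operator of $L$, which is symmetric.
\end{proof}

\begin{lemma}\label{lemma: generic}
Let $0\neq q\in A$, and let $Y\subset V_\C$ be an algebraic set of codimension at least $2$. For almost every $(x,c)\in\Omega\times\R^m$ the following hold.
\begin{enumerate}
\item The polynomial $\delta q$ vanishes neither at $x$ nor at $v$.
\item The real line $x+\R v$ lies in $V^\flat$, and meets the walls only at $q$-generic points.
\item The complex line $x+\C v$ meets $Y$ only at real points which lie on walls.
\end{enumerate}
\end{lemma}

\begin{proof}
The position vector $x$ is horizontal at $x$, so $(\delta q)(v(x,c))$ is not the zero polynomial. This gives (1).

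Let $N$ be a submanifold of a stratum with $e$-dimensional leaves, and suppose $\dim N-e\leq m-2$. The triples $(y,v,t)$ with $y\in N$, $v\perp T_y\g$ and $y-tv\in\Omega$ form a manifold of dimension at most $\dim N+(n-e)+1\leq n+m-1$. Its image under $(y,v,t)\mapsto(y-tv,v)$ has measure zero in the horizontal bundle of $\Omega$, which is $\Omega\times\R^m$. So almost every line misses $N$. The complement of $V^\flat$, the set of wall points which are not $q$-generic, and $Y\cap V^\circ$ are countable unions of such submanifolds. This proves (2), and (3) for real $t$.

Let $W\subset\C^{n+m+1}$ be the Zariski open set on which $\Phi$ is a submersion. Then $W\cap\Phi^{-1}(Y)$ has dimension at most $n+m-1$, so its projection to $\C^{n+m}$ lies in a hypersurface, which almost every real $(x,c)$ avoids. By Lemma \ref{lemma: equifocal}, $W$ contains all $(x,c,t)$ with $(x,c)\in\Omega\times\R^m$ and $t\notin\R$. This completes (3).
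\end{proof}

\subsection{A criterion for polynomiality}

\begin{proposition}\label{proposition: criterion}
Let $\omega$ be a smooth differential form on $V^\flat$ whose coefficients are positively homogeneous of degree $d\in\Z$. Suppose there is $D$ with the following property. For every leaf $L\subset\Omega$ and every $(x,c)\in L\times\R^m$, the value at $(x,c)$ of the form $\Phi_t^*\omega$ on $L\times\R^m$ is a polynomial in $t$ of degree at most $D$, on each interval where $\Phi_t(x,c)\in\Omega$. Then the coefficients of $\omega$ are polynomials.
\end{proposition}

\begin{proof}
Take $(x_0,c_0)$ as in Lemma \ref{lemma: generic}, with direction $v_0$, and let $L=\g(x_0)$. The open cone $V^\flat$ contains the line and the vectors $\pm v_0$. Hence it contains the lines of all $(x,c)$ in a neighborhood of $(x_0,c_0)$ in $L\times\R^m$. For such $(x,c)$, the function $t\mapsto(\Phi_t^*\omega)_{(x,c)}$ is smooth on $\R$, and it is piecewise polynomial off the finitely many roots of $\delta(\Phi_t(x,c))$. It is therefore a single polynomial of degree at most $D$. By interpolation, its coefficients are smooth in $(x,c)$.

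Let $\mathcal{R}$ be the ring of quotients of a polynomial in $t$, with smooth coefficients in $(x,c)$, by a power of the Jacobian of $\Phi_t$. It contains the entries of $(d\Phi_t)^{-1}$ and is closed under differentiation in $(x,c)$. So $g\circ\Phi_t\in\mathcal{R}$ for each coefficient $g$ of $\omega$, and by the chain rule $(\partial^\alpha g)\circ\Phi_t\in\mathcal{R}$ for every multi-index $\alpha$.

Thus $t\mapsto\partial^\alpha g(x_0+tv_0)$ is a rational function, and by Lemma \ref{lemma: equifocal} its poles are real. Since it is smooth on $\R$, it is a polynomial. If $|\alpha|>d$, then
$$\partial^\alpha g(x_0+tv_0)=t^{d-|\alpha|}\,\partial^\alpha g(v_0+x_0/t)\longrightarrow0\qquad\text{as }t\to+\infty,$$
so this polynomial vanishes. Hence $\partial^\alpha g(x_0)=0$ for almost every $x_0$. Since $V^\circ$ is connected, $g$ is a polynomial.
\end{proof}

\section{Semi-invariant polynomials}

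The results of this section involve only $\g$, and hold for any closed infinitesimal foliation.

\subsection{Factors of basic polynomials}

We will use the following observation twice.

\begin{lemma}\label{lemma: roots}
Let $t\mapsto x_\sigma+tv_\sigma$ be a continuous family of lines, with $\sigma$ in a connected space. Suppose $q(x_\sigma+tv_\sigma)$ does not depend on $\sigma$ and is non-zero at $t=0$. If $f$ divides $q$, then $f(x_\sigma+tv_\sigma)/f(x_\sigma)$ does not depend on $\sigma$.
\end{lemma}

\begin{proof}
A non-zero polynomial in one variable has only finitely many divisors with constant term $1$.
\end{proof}

\begin{proposition}\label{proposition: factors}
Let $0\neq q\in A$ be real and homogeneous, let $q=\mathrm{const}\cdot\prod g_j^{e_j}$ be its factorization into irreducible complex polynomials, and write $u_j=\log g_j$ for local logarithms. Then, for all $j$ and $k$,
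\begin{enumerate}
\item $\ip{\nabla a}{\nabla u_j}\in K$ for every $a\in K$,
\item $\ip{\nabla u_j}{\nabla u_k}\in K$ and $\Delta u_j\in K$,
\item $|g_j|^2\in A$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L\subset\Omega$ be a leaf on which $q\neq0$. By Lemmas \ref{lemma: equifocal} and \ref{lemma: roots}, the polynomial $g_j(\Phi_t(x,c))/g_j(x)$ does not depend on $x\in L$. Differentiating at $t=0$ gives (1) for $a=a_i$, and hence for all $a\in K$.

Let $G$ be one of the functions in (2). It is rational and homogeneous of degree $-2$, with poles in $\{q=0\}$. Choose $(x,c)$ as in Lemma \ref{lemma: generic}, where $Y$ is the set on which at least two of the $g_j$ vanish, and let $L=\g(x)$. For $x'\in L$ close to $x$ consider the rational function
$$R(t)=G(\Phi_t(x',c))-G(\Phi_t(x,c)).$$
It vanishes at infinity, and its poles are among the roots $t_0$ of $q(\Phi_t(x,c))$. We claim that near $p=\Phi_{t_0}(x,c)$ the function $G$ differs by a bounded function from one which takes the same values on both lines. There are two cases.

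Suppose first that only one factor $g_l$ vanishes at $p$. Substitute $u_l=(\log q-\sum_{i\neq l}e_iu_i)/e_l$ in $G$. The terms containing $\log q$ belong to $K$, by (1), and so agree on both lines. The other terms are holomorphic near $p$.

Otherwise $t_0$ is real and $p$ is a $q$-generic point of a wall. Write $g_j=r^{\alpha_j}e^{\mathrm{i}\beta_j\varphi}w_j$ as in \eqref{eq: factor}. On $\Omega$, the field $\nabla r$ is locally a combination of the $\nabla a_i$ with basic coefficients. So (1) shows that $\partial_ru_j=\alpha_j/r+\partial_r\log w_j$ is constant on the normal spheres, and \eqref{eq: flat} applies to $\log w_j$. Together with Lemma \ref{lemma: angle}, this gives
$$\ip{\nabla u_j}{\nabla u_k}=\frac{\alpha_j\alpha_k-\beta_j\beta_k}{r^2}+O(1),\qquad \Delta u_j=\alpha_j\Delta\log r+O(1)$$
at real points near $p$. The leading terms are constant on plaques, so they agree on both lines for real $t$ near $t_0$. This proves the claim.

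Hence $R$ has no poles, and so $R=0$. At $t=0$ we get $G(x')=G(x)$. Thus the derivative of $G$ along the leaf vanishes at almost every $x$, which proves (2).

Since $q$ is real, $\bar g_j$ is also a factor of $q$. By (1) and (2), both the gradient of $\log|g_j|$ and its horizontal part have constant length along $L$. The same then holds for its part tangent to $L$, which vanishes at a maximum of $|g_j|$ on $L$. This proves (3).
\end{proof}

\begin{definition}
A \textit{semi-invariant} of $\g$ is a homogeneous polynomial $f$ such that $|f|^2$ is basic. We denote by $B$ the complex linear span of the semi-invariants.
\end{definition}

A \textit{Laplacian algebra} is a subalgebra of $\R[V]$ which contains $|x|^2$ and is preserved by $\Delta$. By the work of Mendes and Radeschi \cite{mendes2,mendes3}, such an algebra is finitely generated, and its level sets are the fibers of a manifold submetry. In particular they are \textit{equidistant}: the distance from a point of one level set to another level set does not depend on the point.

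\begin{theorem}\label{theorem: semi-invariants}
The non-zero semi-invariants are exactly the factors of the non-zero homogeneous basic polynomials. Their span $B$ is the complexification of a Laplacian algebra containing the real basic polynomials.
\end{theorem}

\begin{proof}
A factor of $q$ also divides the real polynomial $|q|^2$, so the first claim follows from Proposition \ref{proposition: factors}. Clearly $B$ contains $A$ and is closed under products and conjugation. If $f\neq0$ is a semi-invariant, then $\Delta f/f=\Delta\log f+\ip{\nabla\log f}{\nabla\log f}$ lies in $K$, by the same proposition. So $|\Delta f|^2$ is basic, and $\Delta f\in B$.
\end{proof}

\subsection{The torus of a closed foliation}

Fix non-zero semi-invariants $f_1,\dots,f_s$ which generate $B$, and which include $|x|^2$ and a set of generators of $A$. The fibers of
$$\pi=(f_1,\dots,f_s)\colon V\longrightarrow\C^s$$
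are equidistant, and each of them lies in a leaf of $\g$. Let $\Omega'\subset\Omega$ be the saturated set on which no $f_j$ vanishes. On $\Omega'$ we consider the $\R^s$-valued form along the leaves
$$\Theta=(d\arg f_1,\dots,d\arg f_s)|_{T\g}.$$

\begin{proposition}\label{proposition: torus}
There is a subtorus $T<\mathbb{T}^s$, with Lie algebra $\ft\subset\R^s$, such that $\Theta(T_x\g)=\ft$ and $\pi(\g(x))=T\cdot\pi(x)$ for all $x\in\Omega'$. For each semi-invariant $f\neq0$ there is $\chi\in\Z^s$ such that $d\arg f=\ip{\chi}{\Theta}$ on $T\g$, wherever both sides are defined.
\end{proposition}

\begin{proof}
Apply Proposition \ref{proposition: factors} to $\prod|f_j|^2$. It shows that, for $\xi\in\R^s$, the squared norm of $\ip{\xi}{\Theta}$ is a basic rational function. So if the closed form $\ip{\xi}{\Theta}$ vanishes at one point of a leaf $L\subset\Omega'$, it vanishes on $L$. This happens exactly when it is exact on $L$, because $L$ is compact. The components of $\Theta/2\pi$ have integral periods, so these $\xi$ form a rational subspace $N_L\subset\R^s$. It is locally constant in $L$, since the leaves near $L$ form a trivial fibration. A rational function which vanishes on an open set vanishes identically, so $N_L$ does not depend on $L$ at all. Let $\ft=N_L^\perp$. Then $\pi$ restricts to a submersion from the compact connected manifold $L$ to a $T$-orbit, which must be onto.

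Write $f$ as a polynomial in $f_1,\dots,f_s$. On a leaf $L\subset\Omega'$ where $f\neq0$, it is then the pullback of a trigonometric polynomial of constant modulus on $T$. This is a unit in the ring of trigonometric polynomials, hence a multiple of a character. So $d\arg f=\ip{\chi}{\Theta}$ on $L$, where $\chi$ is one of the finitely many exponents in the expression for $f$. The product over these exponents of the rational functions $|d\arg f|_{T\g}-\ip{\chi}{\Theta}|^2$ vanishes identically, hence so does one of them.
\end{proof}

\section{The Molino form}

\subsection{Homothetic invariance}

We now return to $\f$. The next lemma is the argument of \cite[Section 5.1]{caramello}. We repeat it because there the Molino sheaf is assumed to be smooth, while continuity is enough for what we need.

\begin{lemma}\label{lemma: homothetic}
Each $X\in\fa$ is invariant on $V^\circ$ under the homotheties of $V$. If $\Sigma$ is a wall and $y\in V^\circ$ is close to $p\in\Sigma$, then $d\rho(X_y)=X_{\rho(y)}$ modulo $T\f$.
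\end{lemma}

\begin{proof}
The Euler field of $V$ is $\f$-foliate, so it commutes with $X$ by Theorem \ref{theorem: molino}. This gives the first claim. By Lemma \ref{lemma: strata} and the homothetic lemma, the radial field $r\partial_r$ is $\f$-foliate on a tube around a neighborhood of $\g(p)$ in $\Sigma$. Multiply it by a smooth function of the generators of $A$ which is supported in the tube and equals $1$ near $\g(p)$. The result is a global foliate field, so it commutes with $X$ on $V^\circ$. Hence $dh_\lambda(X_y)=X_{h_\lambda(y)}$ modulo $T\f$ for $0<\lambda\leq1$. Now apply $d\rho$ and let $\lambda\to0$, using a continuous representative of $X$.
\end{proof}

For $x\in V^\circ$ the evaluation $\fa\to T_x\g/T_x\f$ is an isomorphism. In fact, suppose $X_x=0$, and consider the derivative of $X$ at $x$ on a local quotient of $\f$. It is skew-symmetric. It vanishes on $T_x\g/T_x\f$ because $\fa$ is Abelian, and it takes values in this subspace because $X$ is tangent to the regular foliation $\g|_{V^\circ}$. So the derivative is zero, and $X=0$.

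\begin{definition}
The \textit{Molino form} of $\f$ is the $\fa$-valued $1$-form $\theta$ on $V^\circ$ which vanishes on $T\f$ and on the horizontal bundle of $\g$, and satisfies $\theta(X_x)=X$ for $X\in\fa$.
\end{definition}

On a local quotient of $\f$, this is the connection form of a locally free isometric action of the Abelian algebra $\fa$. Therefore
\begin{equation}\label{eq: theta}
T\f=T\g\cap\ker\theta,\qquad \iota_Ud\theta=0\ \text{ for all }U\in T\g.
\end{equation}
By Lemma \ref{lemma: homothetic}, $\theta$ is invariant under the homotheties of $V$. The second part of that lemma describes it near the walls.

\begin{lemma}\label{lemma: wall}
Near a point $p$ of a wall $\Sigma$ there are a smooth $\fa$-valued $1$-form $\tilde\theta$ and a smooth function $b\colon\Sigma\to\fa$ such that $\theta=\tilde\theta+(b\circ\rho)\,d\varphi$ on $T\g$, outside $\Sigma$.
\end{lemma}

\begin{proof}
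Let $\fa_p=\{X\in\fa\ |\ X_p=0\}$, and let $S$ be a normal sphere over $p$. Since $d\rho$ maps $T_y\f$ onto $T_p\f$, Lemma \ref{lemma: homothetic} shows that $\theta(T_yS)=\fa_p$ for all $y\in S$. Near $p$ in $\Sigma$, choose $1$-forms $\eta_i$ which vanish on $T\f$ and give a coframe of $T\g/T\f$.

Suppose $\fa_p=0$. The same then holds at nearby points of $\Sigma$, so the normal spheres are tangent to $\f$. Thus the forms $\rho^*\eta_i$ give a coframe of $T\g/T\f$ outside $\Sigma$.

Suppose $\fa_p\neq0$. Then $S$ carries a closed $1$-form without zeros, so it is a circle, and it is nowhere tangent to $\f$. By \eqref{eq: dimension}, $\f$ is regular at $p$. A change of normal frame only changes $\pm d\varphi$ by a smooth form, so we may take a frame pulled back from a local quotient of $\f$. Then $\varphi$ is constant on the plaques of $\f$, and the forms $\rho^*\eta_i$ and $d\varphi$ give a coframe of $T\g/T\f$ outside $\Sigma$. On the local quotient, each $X\in\fa$ is a Killing field tangent to the image of $\Sigma$. Its flow commutes with the normal exponential map, so $d\varphi(X)$ is a smooth function of $\rho$.

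In both cases, the values of the coframe on a basis of $\fa$ form an invertible matrix which is a smooth function of $\rho$. Inverting it expresses $\theta|_{T\g}$ in the required form.
\end{proof}

\subsection{Rationality}

\begin{proposition}\label{proposition: rational}
The form $\delta\theta$ has polynomial coefficients.
\end{proposition}

\begin{proof}
We apply Proposition \ref{proposition: criterion} to the components of
$$\omega=da_1\wedge\dots\wedge da_m\wedge\theta,$$
which are homogeneous and depend only on $\theta|_{T\g}$.

Near a wall $\Sigma$, let $y_1,\dots,y_{m-1}$ be transverse coordinates for $\g|_\Sigma$, pulled back by $\rho$. By Whitney's theorem on even functions, each $a_i$ is a smooth function of $(y,r^2)$. So $da_1\wedge\dots\wedge da_m$ is a smooth multiple of $dy_1\wedge\dots\wedge dy_{m-1}\wedge d(r^2)$. Since $d(r^2)\wedge d\varphi=2\,dz_1\wedge dz_2$, Lemma \ref{lemma: wall} shows that $\omega$ extends smoothly to $V^\flat$.

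Let $L\subset\Omega$ be a leaf. By Lemma \ref{lemma: equifocal}, on $L\times\R^m$ we have
$$\Phi_t^*(da_1\wedge\dots\wedge da_m)=P(c,t)\,dc_1\wedge\dots\wedge dc_m,$$
where $P$ is a polynomial of degree bounded independently of $L$. Hence $\Phi_t^*\omega=P(c,t)\,dc\wedge\theta_{c,t}$, where $\theta_{c,t}$ is the pullback of $\theta$ by $\Phi_t(\cdot,c)\colon L\to V$. This map sends $L$ into a leaf, and its velocity $v$ is horizontal. While the image lies in $\Omega$, Cartan's formula and \eqref{eq: theta} give
$$\frac{\partial}{\partial t}\theta_{c,t}(U)=d\theta(v,d\Phi_t(U))+U(\theta(v))=0\qquad\text{for }U\in TL.$$
So the hypothesis of Proposition \ref{proposition: criterion} holds, and $\omega$ is polynomial. Finally, $\theta(\nabla a_i)=0$, so contracting $\omega$ with $\nabla a_1,\dots,\nabla a_m$ gives $\pm\delta\theta$.
\end{proof}

\subsection{The logarithmic expression}

\begin{proposition}\label{proposition: logarithmic}
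There is a surjective linear map $\lambda\colon\ft\to\fa$ such that $\theta=\lambda\circ\Theta$ on $T\g|_{\Omega'}$.
\end{proposition}

\begin{proof}
Surjectivity will be automatic, so we can treat each real component of $\theta$ separately. We denote it again by $\theta$.

We first correct $\theta$ to a closed form. By \eqref{eq: theta} and Proposition \ref{proposition: rational}, $d\theta=\sum_{i<j}b_{ij}\,da_i\wedge da_j$ with $b_{ij}\in K$. Let $\Pi\subset V$ be the horizontal space at a point $x\in\Omega$. It is a linear subspace which contains $x$ and meets all the leaves near $x$. So restriction embeds $K$ in the field $\C(\Pi)$, which is a finite extension of $\C(a_1,\dots,a_m)$. Write $\theta|_\Pi=\sum b_i'\,da_i$, and set
$$\beta=\sum_i b_i\,da_i,\qquad b_i=\frac{\mathrm{Tr}_{\C(\Pi)/K}(b_i')}{[\C(\Pi):K]}\in K.$$
The trace commutes with the derivations $\partial/\partial a_i$ and with the homotheties. Hence $d\beta=d\theta$, and $\theta-\beta$ is a closed rational form which is invariant under homotheties.

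Its polar set is a cone contained in the zero set of a basic polynomial. So it lies in $\{q=0\}$ for some real homogeneous $0\neq q\in A$, whose irreducible factors we denote by $g_j$. The first homology of $V_\C\setminus\{q=0\}$ is generated by loops around the hypersurfaces $\{g_j=0\}$. Subtracting the periods leaves a form with a rational primitive (cf. \cite{cerveau}), that is,
\begin{equation}\label{eq: darboux}
\theta-\beta=\sum_j\mu_j\frac{dg_j}{g_j}+dg,
\end{equation}
where $\mu_j\in\C$ and $g$ is a polynomial divided by a power of $q$. As $g$ is rational and $dg$ is invariant under homotheties, $g$ is homogeneous of degree $0$.

We claim that $g$ is basic. Let $g_0=g-[g]$. Evaluating \eqref{eq: darboux} on $\nabla a_i$ and using Proposition \ref{proposition: factors}, we find that $\ip{\nabla a_i}{\nabla g}$ is basic. By \eqref{eq: average} it equals $\ip{\nabla a_i}{\nabla[g]}$. Thus $g_0$ is constant along horizontal lines. Write $g_0=P/Q$ with $P$ and $Q$ coprime and homogeneous, and suppose $\deg Q>0$. Choose a line as in Lemma \ref{lemma: generic}, for $Y=\{P=Q=0\}$. Since $Q$ divides a power of $q$, we have $Q(v)\neq0$, so $Q$ has a zero $p$ on the complex line. On this line $P$ is a constant multiple of $Q$, hence $p\in Y$. Therefore $p$ is a $q$-generic point of a wall $\Sigma$.

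Near $p$ the function $g_0$ is analytic outside $\Sigma$, and $\partial_rg_0=0$. By \eqref{eq: darboux}, \eqref{eq: factor} and Lemma \ref{lemma: wall}, on the normal spheres we have
$$dg_0=(\kappa\circ\rho)\,d\varphi+\sigma,$$
for a function $\kappa$ on $\Sigma$ and a form $\sigma$ which is smooth near $p$. Pull this identity back to the unit sphere of a normal space by $z\mapsto rz$. The left side does not depend on $r$, while the pullback of $\sigma$ tends to zero with $r$. So $dg_0=(\kappa\circ\rho)\,d\varphi$ on the normal spheres, and $\kappa=0$ because $dg_0$ is exact. It follows that $g_0$ is a function of $\rho$, and hence extends analytically across $\Sigma$. Then $Q$ divides $P$ in the ring of analytic germs at $p$. This is impossible, since $Q(p)=0$ and $Y$ has codimension at least $2$. So $g_0$ is constant, which proves the claim.

Now $\beta$ and $dg$ vanish on $T\g$, and $|g_j|$ is basic. Thus $\theta=\sum\mathrm{i}\mu_j\,d\arg g_j$ on $T\g$. We take real parts and apply Proposition \ref{proposition: torus}.
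\end{proof}

\section{The structure theorem and its applications}

\subsection{The polynomial model}

Let $\fh=\ker\lambda\subset\ft$, and let $H<T$ be the corresponding connected subgroup. By \eqref{eq: theta} and Proposition \ref{proposition: logarithmic}, $T\f=\Theta^{-1}(\fh)$ on $\Omega'$. It remains to extend this description to all of $V$. For $p\in V$ let $J=\{j\ |\ f_j(p)\neq0\}$, a set which is constant along $\g(p)$. We write $\pr_J\colon\R^s\to\R^J$ for the projection, and $\Theta_J=(d\arg f_j)_{j\in J}$ for the resulting form on $\g(p)$.

\begin{proposition}\label{proposition: tangent}
For every $p\in V$ we have $\pi(\g(p))=T\cdot\pi(p)$ and
$$T_p\f=\{U\in T_p\g\ |\ \Theta_J(U)\in\pr_J(\fh)\}.$$
\end{proposition}

\begin{proof}
Let $L\subset\Omega'$ be a leaf of $\g$ at a small distance $\varepsilon$ from $\g(p)$, and let $\rho\colon L\to\g(p)$ be the closest point projection. It is a surjective submersion, and $d\rho(T_y\f)=T_{\rho(y)}\f$. By the homothetic lemma, basic polynomials have the same restriction to all the segments from $\rho(y)$ to $y\in L$. Applying Lemma \ref{lemma: roots} to $|f_j|^2$, we obtain that
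\begin{equation}\label{eq: phase}
f_j(y)/f_j(\rho(y))\ \text{ does not depend on }y\in L,\ \text{ for }j\in J.
\end{equation}
Since $\pi(L)$ is a $T$-orbit, so is $\pi(\g(p))$. Moreover $\rho^*\Theta_J=\pr_J\circ\,\Theta$, which shows that $\Theta_J(T_p\f)\subset\pr_J(\fh)$.

For the converse, let $Z=\rho^{-1}(p)\subset L$ and fix $y\in Z$. Let $T_p<T$ be the stabilizer of $\pi(p)$, whose Lie algebra is $\ft_p=\ft\cap\ker\pr_J$. We claim that $\pi(Z)=T_p\cdot\pi(y)$. One inclusion follows from \eqref{eq: phase}. For the other, let $\tau\in T_p$ and choose $y'\in L$ with $\pi(y')=\tau\cdot\pi(y)$. By \eqref{eq: phase}, $\pi(\rho(y'))=\pi(p)$. So the fibers of $\pi$ through $y'$ and $p$ are at distance at most $\varepsilon$. They are equidistant, hence there is $y''$ with $\pi(y'')=\pi(y')$ and $|y''-p|\leq\varepsilon$. Then $y''\in L$ and $\rho(y'')=p$, which proves the claim.

By Sard's theorem we can therefore choose $y\in Z$ with $\Theta(T_yZ)=\ft_p$. Let $U\in T_p\g$ satisfy $\Theta_J(U)=\pr_J(\xi)$ with $\xi\in\fh$, and lift it to $U'\in T_yL$. Then $\Theta(U')-\xi\in\ft_p$. After changing $U'$ by a vector in $T_yZ=\ker d\rho$, we have $\Theta(U')=\xi$. So $U'\in T_y\f$ and $U=d\rho(U')\in T_p\f$.
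\end{proof}

\begin{theorem}[Polynomial model]\label{theorem: structure}
Let $\f$ be an infinitesimal foliation. With $\pi$, $T$ and $H$ as above, the following hold.
\begin{enumerate}
\item The map $\pi$ and the torus $T$ are constructed from $\overline{\f}$ alone. The fibers of $\pi$ are equidistant, and the leaves of $\overline{\f}$ are the non-empty preimages of $T$-orbits.
\item The leaves of $\f$ are the path components of the preimages of $H$-orbits.
\item The group $H$ is dense in $T$, and the structural algebra of $\f$ is $\fa\cong\ft/\fh$.
\end{enumerate}
\end{theorem}

\begin{proof}
The torus $T$ acts trivially on the coordinates of $\pi$ which generate $A$, and these separate the leaves of $\g$. Together with Proposition \ref{proposition: tangent}, this gives (1).

By the same proposition, each leaf of $\f$ is mapped into an $H$-orbit. Conversely, a path in $\pi^{-1}(H\cdot\pi(p))$ through $p$ stays in $\g(p)$. Compose the map $\pi\colon\g(p)\to T\cdot\pi(p)$ with a local transverse coordinate map for the foliation of $T\cdot\pi(p)$ by $H$-orbits. The composition has kernel $T\f$, which has constant rank on $\g(p)$, so its level sets are locally the plaques of $\f$. Along the path it takes countably many values, and is therefore locally constant. This proves (2).

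For $x\in\Omega'$, the torus $T$ acts freely on $\pi(\g(x))$ and $\f(x)$ is dense in $\g(x)$. So $H$ is dense in $T$. The last claim is Proposition \ref{proposition: logarithmic}.
\end{proof}

Theorem \ref{theoremA} follows by applying this to the cone over a foliation of the sphere. The following example shows the model at work outside the homogeneous setting.

\begin{example}
Let $P_0,\dots,P_d$ be a Clifford system on $\R^{2l}$, with $d\geq3$ and $l>d+1$, and put $p_i(x)=\ip{P_ix}{x}$. The level sets of $(p_0,\dots,p_d)$ form a singular Riemannian foliation of the sphere, which is in general not homogeneous \cite{radeschi}. The isometric flow generated by $P_0P_1+\mu P_2P_3$ permutes its leaves. Saturating them by this flow gives a singular Riemannian foliation, which is not closed if $\mu$ is irrational. It is the pullback of the orbits of $\{(e^{\mathrm{i}t},e^{\mathrm{i}\mu t},1,\dots,1)\}$ by the map $(p_0+\mathrm{i}p_1,\,p_2+\mathrm{i}p_3,\,p_4,\dots,p_d)$. The first two components are factors of the basic polynomials $p_0^2+p_1^2$ and $p_2^2+p_3^2$.
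\end{example}

\begin{remark}
We do not show that the action of $T$ on $\pi(V)$ lifts to a linear action on $V$, nor that the fibers of $\pi$ are spanned by smooth vector fields. In particular, Theorem \ref{theorem: structure} does not settle the strong Molino conjecture on the smoothness of $\mathscr{C}_\f$, which is discussed in \cite{caramello}.
\end{remark}

\subsection{Finite generation}

\begin{theorem}\label{theorem: finite generation}
For an infinitesimal foliation, there are finitely many polynomial vector fields which generate the module of smooth vector fields tangent to the leaves over every open subset of $V$. The same holds for a singular Riemannian foliation of a round sphere and, in a suitable chart around each point, for any singular Riemannian foliation.
\end{theorem}

\begin{proof}
Let $\f$ be infinitesimal and let $Y$ be a smooth vector field on an open set $O\subset V$. Consider the equations
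\begin{equation}\label{eq: system}
da(Y)=0\ \text{ for $a$ in a finite set of real generators of $A$},\qquad \delta\theta(Y)=0.
\end{equation}
By Proposition \ref{proposition: rational}, this is a finite linear system with polynomial coefficients. If $Y$ is tangent to $\f$, it solves the system on $O\cap\Omega$, and hence on $O$. Conversely, let $Y$ be a solution. Its flow preserves the basic polynomials, so $Y$ is tangent to $\g$ everywhere, and $\Theta(Y)\in\fh$ on $O\cap\Omega'$. For $p\in O$, the functions $d\arg f_j(Y)$ with $j\in J$ are continuous near $p$. Therefore $\Theta_J(Y_p)\in\pr_J(\fh)$, and $Y_p\in T_p\f$ by Proposition \ref{proposition: tangent}. So the fields tangent to $\f$ are exactly the solutions of \eqref{eq: system}.

The polynomial solutions form a finitely generated $\R[V]$-module. At each point, the ring of smooth germs is flat over the ring of analytic germs \cite[Chapter VI, Corollary 1.12]{malgrange}, which is flat over $\R[V]$. Hence every smooth solution is locally a smooth combination of the polynomial generators. A partition of unity makes this global on $O$.

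A field tangent to a foliation of the unit sphere extends by homogeneity to a field on $V\setminus\{0\}$ tangent to its cone, so the case of spheres follows by restriction. Finally, an arbitrary singular Riemannian foliation is locally diffeomorphic to an open part of a product $\R^d\times\f$, with $\f$ infinitesimal and $\R^d$ a single leaf (see \cite[Proposition 6.5]{molino} and \cite[Section 2]{thorbergsson}). Its tangent fields are again the solutions of \eqref{eq: system}, now read on $\R^d\times V$, and the same argument applies.
\end{proof}

\begin{corollary}\label{corollary: groupoid}
For every singular Riemannian foliation $\f$ of a manifold $M$, the compactly supported elements of $\mathfrak{X}(\f)$ form a singular foliation in the sense of \cite{androulidakis}, and so define a holonomy groupoid. Over each relatively compact open subset of $M$, this module has a resolution of finite length by sections of vector bundles, and a universal Lie $\infty$-algebroid.
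\end{corollary}

\begin{proof}
The module is involutive, and by Theorem \ref{theorem: finite generation} it has finitely many real analytic generators in suitable charts. The holonomy groupoid of such a module is constructed in \cite{androulidakis}. The last assertion is \cite[Theorems 2.4 and 2.7]{lavau}, which apply to locally real analytic singular foliations.
\end{proof}

\begin{thebibliography}{99}

\bibitem{alex5} M. Alexandrino, M. Radeschi: \textit{Isometries between leaf spaces}, Geom. Dedicata \textbf{174} (2015), 193--201.

\bibitem{alex4} M. Alexandrino, M. Radeschi: \textit{Closure of singular foliations: the proof of Molino's conjecture}, Compos. Math. \textbf{153} (2017), 2577--2590.

\bibitem{androulidakis} I. Androulidakis, G. Skandalis: \textit{The holonomy groupoid of a singular foliation}, J. Reine Angew. Math. \textbf{626} (2009), 1--37.

\bibitem{bochnak} J. Bochnak, M. Coste, M.-F. Roy: \textit{Real Algebraic Geometry}, Springer-Verlag, 1998.

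\bibitem{caramello} F. Caramello: \textit{Equivariant basic cohomology of singular Riemannian foliations}, arXiv:2209.12334.

\bibitem{cerveau} D. Cerveau, J.-F. Mattei: \textit{Formes int\'egrables holomorphes singuli\`eres}, Ast\'erisque \textbf{97}, 1982.

\bibitem{ghys} E. Ghys: \textit{Feuilletages riemanniens sur les vari\'et\'es simplement connexes}, Ann. Inst. Fourier (Grenoble) \textbf{34}(4) (1984), 203--223.

\bibitem{gromoll} D. Gromoll, K. Grove: \textit{The low-dimensional metric foliations of Euclidean spheres}, J. Differential Geom. \textbf{28} (1988), 143--156.

\bibitem{haefliger} A. Haefliger, E. Salem: \textit{Riemannian foliations on simply connected manifolds and actions of tori on orbifolds}, Illinois J. Math. \textbf{34} (1990), 706--730.

\bibitem{hironaka} H. Hironaka, H. Matsumura: \textit{Formal functions and formal embeddings}, J. Math. Soc. Japan \textbf{20} (1968), 52--82.

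\bibitem{lavau} C. Laurent-Gengoux, S. Lavau, T. Strobl: \textit{The universal Lie $\infty$-algebroid of a singular foliation}, Doc. Math. \textbf{25} (2020), 1571--1652.

\bibitem{invitation} C. Laurent-Gengoux, R. Louis, L. Ryvkin: \textit{An invitation to singular foliations}, arXiv:2407.14932.

\bibitem{lin} S. Lin, R. Mendes, M. Radeschi: \textit{Manifold submetries from compact homogeneous spaces}, arXiv:2512.16606.

\bibitem{lytchak} A. Lytchak, M. Radeschi: \textit{Algebraic nature of singular Riemannian foliations in spheres}, J. Reine Angew. Math. \textbf{744} (2018), 265--273.

\bibitem{thorbergsson} A. Lytchak, G. Thorbergsson: \textit{Curvature explosion in quotients and applications}, J. Differential Geom. \textbf{85} (2010), 117--139.

\bibitem{wilking} A. Lytchak, B. Wilking: \textit{Riemannian foliations of spheres}, Geom. Topol. \textbf{20} (2016), 1257--1274.

\bibitem{malgrange} B. Malgrange: \textit{Ideals of Differentiable Functions}, Oxford University Press, 1966.

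\bibitem{mendes} R. Mendes, M. Radeschi: \textit{A slice theorem for singular Riemannian foliations, with applications}, Trans. Amer. Math. Soc. \textbf{371} (2019), 4931--4949.

\bibitem{mendes2} R. Mendes, M. Radeschi: \textit{Laplacian algebras, manifold submetries, and the inverse invariant theory problem}, Geom. Funct. Anal. \textbf{30} (2020), 536--573.

\bibitem{mendes3} R. Mendes, M. Radeschi: \textit{Maximality of Laplacian algebras, with applications to invariant theory}, Ann. Mat. Pura Appl. \textbf{202} (2023), 1011--1031.

\bibitem{molino} P. Molino: \textit{Riemannian Foliations}, Progress in Mathematics \textbf{73}, Birkh\"auser, 1988.

\bibitem{munzner} H. M\"unzner: \textit{Isoparametrische Hyperfl\"achen in Sph\"aren}, Math. Ann. \textbf{251} (1980), 57--71.

\bibitem{nahari} H. Nahari, T. Strobl: \textit{The minimal Lie groupoid and infinity algebroid of the singular octonionic Hopf foliation}, arXiv:2412.21135.

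\bibitem{radeschi} M. Radeschi: \textit{Clifford algebras and new singular Riemannian foliations in spheres}, Geom. Funct. Anal. \textbf{24} (2014), 1660--1682.

\end{thebibliography}
\end{document}
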